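# Unbounded Context Switching for Valence Systems: Reachability in Petri Nets with Unordered Data Is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study valence systems with an unbounded supply of anonymous threads. Every thread owns a memory given by a graph monoid, and the only scheduling primitive leaves the current thread for some other one. Our main result is that reachability is undecidable once a thread has four counters, none of which can be tested for zero. Such systems are Petri nets with unordered data, so the result settles the long-standing question of whether reachability is decidable for these nets. It is not, even for one fixed net. The proof shows that inequality tests suffice to enforce that names are fresh. We also show that bounding the context switches of each thread restores decidability for every graph monoid, and that the bounded problem is Ackermann-complete.

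## 1 Introduction

Bounded context switching (BCS) makes the verification of concurrent programs decidable by exploring only those runs in which control rarely changes hands [17]. Meyer, Muskalla, and Zetzsche [15] showed that the technique does not depend on what the threads store. They work with valence systems, whose memory is described by a finite graph, and place bounded reachability in NP for every graph. For threads with stacks, some restriction is unavoidable, since two stacks simulate a tape. For a fixed number of threads with counters, none is needed: the system is a Petri net, and reachability is decidable.

We ask what happens when the number of threads is not fixed. The finite control gets infinitely many copies of the memory, one per thread. Threads have no names that the program could read. A transition either operates on the memory of the current thread or switches to a different thread, chosen non-deterministically.

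For counters, this is a well-known model. Think of a counter as a place, and of its value in a thread as the number of tokens that carry the identity of that thread. The result is a *Petri net with unordered data* [11, 7]. Stacks, branching, and data are three classical extensions of Petri nets whose reachability problems resisted solution for many years. The first two were recently shown to be decidable [6, 2]. The third has, to our knowledge, remained open.

Our main result is that it is *undecidable*. Four counters per thread suffice.

The proof is short and elementary. A program that could ask for a *fresh* thread, one it has never used, would have zero tests. It could abandon the old thread, and anything left there would spoil the final configuration. Our programs can only ask for a thread that differs from the current one. They may keep a registry of old threads and compare a candidate with each entry, but without zero tests they cannot tell whether they have seen all entries. So zero tests need freshness, and freshness needs zero tests. We turn this circle into an induction that runs backwards. The target configuration forces the last comparison to be exhaustive. Hence the last thread is fresh, which forces the previous comparison to be exhaustive, and so on.

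We add two results. Undecidability extends to all storage graphs except some cliques with at most three Petri net counters. In the other direction, a context bound for each thread makes reachability decidable for every graph, and Ackermann-complete as soon as there is one Petri net counter.

**Related Work.** Nets whose tokens carry data were introduced by Lazić et al. [11], who showed coverability and termination to be decidable. Reachability is known to be undecidable if the data are ordered [11], or if the net has a primitive that creates fresh names. The latter result is due to Rosa-Velardo and de Frutos-Escrig [18], and the idea of testing for zero by abandoning a name is theirs. Our contribution is to do without the primitive.

For nets with equality and inequality tests only, a line of work has solved increasingly close relatives of reachability. Place-boundedness is decidable [7], the state equation can be solved in NP [8], and continuous reachability is in P [5]. Kamiński and Lasota [10] decide whether two markings are reachable from each other, and list reachability as open. The known lower bound was Ackermann-hardness, which holds already for coverability [12].

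Forcing loops to be exhaustive by a test at the end of the run is the basis of the lower bounds for ordinary Petri nets [3, 4, 13]. There, the number of loops that can be controlled is tied to the number of counters. Here, each loop obtains a new counter from the loop that follows it.

Valence systems over finite graphs have been studied with unrestricted runs [20], bounded context switches [15], and bounded scopes [19]. Context bounds per thread are due to Atig, Bouajjani, and Qadeer [1], who treat threads with stacks. Our decidability result combines their idea of counting suspended threads with the theorem of [15].

## 2 Threaded Valence Systems over Graph Monoids

**Graph Monoids.** We follow the notation of [15]. Let $G=(V,I)$ be a finite undirected graph, possibly with self-loops, and let $G^-$ be $G$ without its loops. The *operations* are $\mathcal O=\{o^+,o^-\mid o\in V\}$, and a *computation* is a word over $\mathcal O$. Let $\cong$ be the least congruence with $o^+.o^-\cong\varepsilon$ for all $o$ in which the operations on $o_1$ commute with those on $o_2$ whenever $o_1\mathrel I o_2$. The *graph monoid* is $\mathcal O^*/{\cong}$. A computation $w$ is *neutral* if $w\cong\varepsilon$.

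Erasing the operations outside an induced subgraph respects $\cong$. Hence a computation over an induced subgraph is neutral in the subgraph if and only if it is neutral in $G$.

If $G^-$ is a clique, the vertices are counters. A vertex without a loop is a *Petri net counter*, and a vertex with a loop is a *blind counter*. A computation is then neutral if and only if all counters return to zero and no Petri net counter becomes negative on the way.

**Threaded Valence Systems.** A *threaded valence system* over $G$ is a pair $A=(Q,\to)$, where $Q$ is a finite set of states and $\to\ \subseteq Q\times(\mathcal O\cup\{\varepsilon,\mathsf{sw}\})\times Q$. The *threads* are the natural numbers. A *configuration* $(q,t,\mu)$ consists of a state, the current thread, and a map $\mu:\mathbb N\to\mathcal O^*$ that records what each thread has executed.

A transition labeled $x\in\mathcal O\cup\{\varepsilon\}$ changes the state and appends $x$ to $\mu(t)$. A transition labeled $\mathsf{sw}$ changes the state and replaces $t$ by an arbitrary thread $t'\neq t$. The $\mathsf{sw}$-transitions cut a run into *visits*, each of which belongs to one thread.

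Given states $q_{init}$ and $q_{fin}$, a run is *accepting* if it starts in $q_{init}$ with thread $0$ and all computations empty, and ends in $q_{fin}$ with all computations neutral.

**What about Data?** We use the definition from [7]. A *Petri net with unordered data* has finitely many places and transitions. A *marking* is a finite multiset of tokens $p(d)$, where $p$ is a place and $d\in\mathbb N$ is a datum. A transition is a pair of finite multisets of terms $p(x)$, where $x$ is a variable. To fire it, one assigns pairwise distinct data to its variables, removes the first multiset from the marking, and adds the second. The *reachability problem* asks whether one given marking can be transformed into another.

Let $A$ be a threaded valence system over a loop-free clique. We define a net $\mathcal N_A$ with places $Q\uplus V$ and the following transitions.

| In $A$ | In $\mathcal N_A$ |
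|---|---|
| $p\xrightarrow{\varepsilon}q$ | $p(x)\Rightarrow q(x)$ |
| $p\xrightarrow{o^+}q$ | $p(x)\Rightarrow q(x),\,o(x)$ |
| $p\xrightarrow{o^-}q$ | $p(x),\,o(x)\Rightarrow q(x)$ |
| $p\xrightarrow{\mathsf{sw}}q$ | $p(x)\Rightarrow q(y)$ |
| final state | $q_{fin}(x)\Rightarrow\emptyset$ |

**Lemma 2.1.** *$A$ has an accepting run if and only if $\mathcal N_A$ reaches the empty marking from the marking $q_{init}(0)$.*

*Proof.* A marking with a single token $q(t)$ in the places $Q$ describes state $q$ and current thread $t$. The number of tokens $o(d)$ is the value of counter $o$ in thread $d$. The first four rows perform exactly the steps of $A$ that keep the counters non-negative. The last row ends the firing sequence, and leaves the empty marking exactly if all counters are zero. ∎

## 3 Unbounded Context Switching

We study reachability with no restriction on the switches.

> **Reachability with unboundedly many threads** ($\mathsf{REACH}(G)$)
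> **Given:** A threaded valence system $A$ over $G$, states $q_{init}$ and $q_{fin}$.
> **Decide:** Does $A$ have an accepting run?

The main result is the following.

**Theorem 3.1.** *Let $G^-$ be a clique on four vertices, at least three of which have no loop in $G$. Then $\mathsf{REACH}(G)$ is undecidable.*

**Corollary 3.2.** *Reachability in Petri nets with unordered data is undecidable. This holds for one fixed net with at most two variables per transition, and with the empty marking as the target. In the instances, only three places ever hold more than three tokens.*

The corollary carries over to nets over any infinite data domain, provided transitions can test equality and inequality.

Both features of the model are needed. If the number of threads is fixed, a system over counters is an ordinary Petri net. So Theorem 3.1 implies that the number of threads an accepting run needs has no computable bound. If $\mathsf{sw}$ were allowed to stay on the current thread, we could add up the counters of all threads and would again obtain an ordinary Petri net.

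The proof has two steps. Section 4 describes a protocol that passes a number from thread to thread. The protocol allows the same thread to be chosen twice and loops to be left early. We show that neither happens in an execution that ends successfully. This is the main technical result. Section 5 uses the protocol to simulate two-counter machines and implements it in a threaded valence system.

## 4 Fresh Threads

In this section, every thread $t$ has three counters. The *pile* $c(t)$ may take any integer value. The *registry counters* $r(t)$ and $s(t)$ must remain non-negative. Intuitively, $r$ holds the registry entries that have not yet been inspected in the current round, and $s$ holds the others.

**Definition 4.1.** An *execution* with start value $N\ge1$ consists of threads $x_0,\dots,x_n$, where $n\geq 1$ and $x_j\ne x_{j+1}$, and of rounds $1,\dots,n$. Initially $r(x_0)=c(x_1)=N$, and all other counters are zero. Round $j<n$ applies (R1) at least once and then (R2) any number of times. Round $n$ applies (R3) any number of times.

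- **(R1)** Choose a *weight* $e\ge2$ and a thread $z\ne x_j$. Decrement $c(x_j)$ and $r(z)$, and increment $s(z)$. Add $e$ to $c(x_{j+1})$ and $e-1$ to $s(x_j)$.
- **(R2)** Choose any thread $z$. Decrement $s(z)$ and increment $r(z)$.
- **(R3)** Choose a thread $z\ne x_n$. Decrement $c(x_n)$ and $r(z)$.

Applications of (R1) and (R3) are called *moves*. The execution is *successful* if every pile is zero at the end. Its *trace* is $u_1,\dots,u_{n-1}$, where $u_j$ is the word of weights used in round $j$.

Write $|u|$ for the length of a word of weights and $\Sigma u$ for their sum. A sequence $u_1,\dots,u_{n-1}$ is *chained from $N$* if $|u_j|=N_j$ for all $j<n$, where $N_1=N$ and $N_{j+1}=\Sigma u_j$.

**Theorem 4.2.**
1. *In a successful execution with start value $N$, the threads $x_0,\dots,x_n$ are pairwise distinct and the trace is chained from $N$.*
2. *Every sequence of words over $\{2,3,\dots\}$ that is chained from $N$ is the trace of an execution in which all counters, including the piles, stay non-negative and end at zero.*

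**Counting Moves.** Fix an execution and put $\mathit{reg}(t)=r(t)+s(t)$. The sum of all piles always equals the sum of all values $\mathit{reg}(t)$. Indeed, both start at $N$, Rule (R1) adds $e-1$ to both, (R2) changes neither, and (R3) subtracts one from both.

Let $T_j$ be this common sum at the start of round $j$, and let $\ell_j$ be the number of moves in round $j$. We call the round *full* if $\ell_j=T_j$. A full round certifies that its thread is fresh.

**Lemma 4.3.** *If round $j$ is full, then $x_j\notin\{x_0,\dots,x_{j-1}\}$.*

*Proof.* Every move of round $j$ decrements $r$ on a thread other than $x_j$, and no counter $r$ is incremented before the moves of the round are over. Since $r$ and $s$ are non-negative, the values at the start of the round satisfy
$$\ell_j\ \le\ \sum_{z\ne x_j}r(z)\ \le\ T_j-\mathit{reg}(x_j).$$
If the round is full, we therefore have $\mathit{reg}(x_j)=0$ at its start.

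On the other hand, $\mathit{reg}(x_0)\ge1$ holds initially. Every round $i<j$ raises $\mathit{reg}(x_i)$, because it contains a move of weight at least two. Rules (R1) and (R2) do not lower $\mathit{reg}$ on any thread. Hence $\mathit{reg}$ is positive on all of $x_0,\dots,x_{j-1}$ when round $j$ starts. ∎

**From the Last Round to the First.** In turn, a fresh thread certifies that the preceding round was full.

**Lemma 4.4.** *In a successful execution, every round is full.*

*Proof.* We use descending induction on $j$. Round $n$ lowers the sum of the piles from $T_n$ to zero, by one per move. So it is full.

Let $j<n$ and assume that rounds $j+1,\dots,n$ are full. Applying Lemma 4.3 to each of them shows that $x_{j+1}$ differs from all $x_i$ with $i\ne j+1$. Consequently, the pile of $x_{j+1}$ starts at zero and changes in two rounds only. Round $j$ raises it by $\Sigma u_j$, and round $j+1$ lowers it by $\ell_{j+1}=T_{j+1}$. The pile ends at zero, so
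$$T_{j+1}=\Sigma u_j .$$
Adding up the effect of round $j$ on all piles gives
$$T_{j+1}=T_j-\ell_j+\Sigma u_j .$$
The two equations yield $\ell_j=T_j$. ∎

*Proof of Theorem 4.2.* For (1), Lemmas 4.3 and 4.4 show that the threads are distinct. We have $T_1=N$, and for $j<n$ fullness gives $|u_j|=T_j$ and hence $T_{j+1}=\Sigma u_j$. So the trace is chained.

For (2), choose pairwise distinct threads. We maintain the following invariant at the start of round $j$:

- The pile of $x_j$ is $N_j$, and all other piles are zero.
- All counters $s$ are zero.
- The counters $r$ sum to $N_j$ and vanish outside $x_0,\dots,x_{j-1}$.

For $j<n$, we can then make $N_j=|u_j|$ moves with the weights $u_j$, using each unit of $r$ once. Afterwards we apply (R2) until all counters $s$ are zero. This establishes the invariant for $j+1$. In round $n$, we make $N_n$ moves, which clears all counters. ∎

## 5 Simulation Procedure

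**Encoding Two Counters.** A *two-counter machine* is a finite directed graph with a start state and a halting state. Its edges are labeled by instructions $\mathsf{inc}_i$, $\mathsf{dec}_i$, $\mathsf{zero}_i$ for $i\in\{1,2\}$. A decrement is enabled if counter $i$ is positive, and a zero test if it is zero. By Minsky's theorem [16], there is a fixed machine $M$ for which it is undecidable, given $a\in\mathbb N$, whether the halting state is reachable from the start state with counter values $(a,0)$.

We represent the values $(a_1,a_2)$ after $h$ steps by the number $2^{a_1}3^{a_2}7^h$. The factor $7$ allows all weights to be at least two. To each instruction $\mathit{op}$, we assign a regular language $K_{\mathit{op}}$ of non-empty words of weights. We write $\langle e\rangle$ for the letter with weight $e$.

| $\mathit{op}$ | $K_{\mathit{op}}$ | Lengths $N\geq 1$ that occur | Sum |
|---|---|---|---|
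| $\mathsf{inc}_1$ | $\langle14\rangle^+$ | all | $14N$ |
| $\mathsf{inc}_2$ | $\langle21\rangle^+$ | all | $21N$ |
| $\mathsf{dec}_1$ | $(\langle3\rangle\langle4\rangle)^+$ | $2\mid N$ | $7N/2$ |
| $\mathsf{dec}_2$ | $(\langle2\rangle\langle2\rangle\langle3\rangle)^+$ | $3\mid N$ | $7N/3$ |
| $\mathsf{zero}_1$ | $\langle7\rangle(\langle7\rangle\langle7\rangle)^*$ | $2\nmid N$ | $7N$ |
| $\mathsf{zero}_2$ | $(\langle7\rangle\cup\langle7\rangle\langle7\rangle)(\langle7\rangle\langle7\rangle\langle7\rangle)^*$ | $3\nmid N$ | $7N$ |

Call a sequence $u_1,\dots,u_{n-1}$ *legal* if the graph of $M$ has a path from the start state to the halting state with labels $\mathit{op}_1,\dots,\mathit{op}_{n-1}$ such that $u_j\in K_{\mathit{op}_j}$ for all $j$.

**Lemma 5.1.** *$M$ halts from $(a,0)$ if and only if some legal sequence is chained from $2^a$.*

*Proof.* By the table, $K_{\mathit{op}}$ contains a word of length $2^{a_1}3^{a_2}7^h$ exactly if $\mathit{op}$ is enabled in $(a_1,a_2)$. The sum of that word is $2^{a_1'}3^{a_2'}7^{h+1}$, where $(a_1',a_2')$ is the result of the instruction. The claim follows by induction along the path. ∎

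**Finding Threads Again.** During round $j$, the protocol keeps returning to $x_j$ and $x_{j+1}$, whereas a switch picks an arbitrary other thread. We use the fourth counter $m$ to mark the two threads. Name the vertices of $G$ as $c,r,s,m$ so that $r$, $s$, and $m$ have no loop.

We describe the system by regular expressions over $\mathcal O\cup\{\mathsf{sw}\}$ and use two abbreviations. The word $\mathsf{jump}=\mathsf{sw}.\mathsf{sw}$ leads to any thread, possibly the current one. The word $\mathsf{has}_i=(m^-)^i.(m^+)^i$ changes nothing and requires $m\ge i$ on the current thread. Define

$$
\begin{aligned}
\mathsf{Init}_N&=(r^+)^N.\,\mathsf{sw}.\,(c^+)^N.\,m^+\\
\mathsf{Move}_e&=\mathsf{sw}.\,\mathsf{has}_1.\,c^-.\,(s^+)^{e-1}.\ \ \mathsf{sw}.\,r^-.\,s^+.\ \ \mathsf{jump}.\,\mathsf{has}_2.\,(c^+)^e\\
\mathsf{Round}_{\mathit{op}}&=\mathsf{sw}.\,m^+.\,m^+.\ \ \widehat K_{\mathit{op}}.\ \ \mathsf{sw}.\,m^-.\ \ (\mathsf{jump}.\,s^-.\,r^+)^*.\ \ \mathsf{jump}.\,m^-\\
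\mathsf{Last}&=(c^-.\,\mathsf{sw}.\,r^-.\,\mathsf{sw}.\,\mathsf{has}_1)^*.\ m^-
\end{aligned}
$$

Here, $\widehat K_{\mathit{op}}$ is $K_{\mathit{op}}$ with each letter $\langle e\rangle$ replaced by $\mathsf{Move}_e$.

The system $A_N$ is obtained from the graph of $M$ by replacing each edge labeled $\mathit{op}$ with an automaton for $\mathsf{Round}_{\mathit{op}}$. We connect a new state $q_{init}$ to the start state by $\mathsf{Init}_N$, and the halting state to a new state $q_{fin}$ by $\mathsf{Last}$. A run from the initial configuration to $q_{fin}$ is *admissible* if it never makes $m$, $r$, or $s$ negative on any thread.

**Lemma 5.2.** *On the counters $c,r,s$, the admissible runs of $A_N$ perform exactly the executions with start value $N$, first thread $x_0=0$, and a legal trace. They end with $m=0$ on all threads.*

*Proof.* Consider an admissible run. We show that at the start of round $j$, the current thread $x_j$ has $m=1$ and all other threads have $m=0$. For $j=1$, this is established by $\mathsf{Init}_N$, which also sets the initial values of Definition 4.1.

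The word $\mathsf{Round}_{\mathit{op}}$ first selects a thread $x_{j+1}\ne x_j$ and gives it $m=2$. Suppose $\mathsf{Move}_e$ starts on $x_{j+1}$. Its first switch leads to a different thread with $m\ge1$, which can only be $x_j$. Its second switch leads to some $z\ne x_j$. The jump leads to a thread with $m\ge2$, which can only be $x_{j+1}$. So $\mathsf{Move}_e$ performs (R1) with weight $e$ and ends on the thread where it started.

After the moves, $\mathsf{sw}.m^-$ has to reach $x_j$ and removes its mark. The loop performs (R2). Finally, $\mathsf{jump}.m^-$ has to reach $x_{j+1}$ and leaves it with $m=1$. This is the invariant for round $j+1$.

In $\mathsf{Last}$, only $x_n$ is marked. Every iteration performs (R3) and returns to $x_n$, and the final $m^-$ removes the mark.

Conversely, an execution with a legal trace prescribes the thread to be reached after each switch or jump. Each single switch connects two different threads, and each jump can pass through a third thread. So the execution is performed by an admissible run. ∎

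*Proof of Theorem 3.1.* Given $a$, we construct $A_N$ for $N=2^a$.

An accepting run of $A_N$ is admissible and ends with all piles at zero. By Lemma 5.2, it performs a successful execution with a legal trace. By Theorem 4.2(1), the trace is chained from $N$, so $M$ halts by Lemma 5.1.

If $M$ halts, Lemma 5.1 provides a legal sequence chained from $N$. Theorem 4.2(2) turns it into an execution, in which we may rename the threads so that $x_0=0$. Lemma 5.2 turns this into a run in which all four counters stay non-negative and end at zero on every thread. The run is accepting whether or not $c$ has a loop. ∎

*Proof of Corollary 3.2.* Take $G$ loop-free and apply Lemma 2.1. Only the part $\mathsf{Init}_N$ depends on the input. We remove it and start from the marking it produces. Up to renaming the data, this marking has $N$ tokens $r(0)$, $N$ tokens $c(1)$, one token $m(1)$, and one token with datum $1$ in the start state of $M$. The remaining net is fixed. The place $m$ never holds more than three tokens, and the places for the states hold at most one. ∎

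## 6 Undecidability for Fixed Graphs

Theorem 3.1 provides the difficult case of a statement about arbitrary storage graphs.

**Theorem 6.1.** *$\mathsf{REACH}(G)$ is undecidable if $G^-$ is not a clique. It is also undecidable if $G$ has at least four vertices, three of which have no loop.*

*Proof.* If $G^-$ is a clique, the second statement is Theorem 3.1 applied to an induced subgraph. So assume that $u$ and $v$ are distinct and non-adjacent. We simulate two stacks. To cope with loops and with anonymous threads, we use a padding technique that goes back to Kambites [9].

For $i\in\{1,2,3\}$, let $X_i^+=(v^+)^i.u^+.(v^+)^i$ and $X_i^-=(v^-)^i.u^-.(v^-)^i$. We treat these words as letters. Since $X_i^+.X_i^-\cong\varepsilon$, every well-bracketed word over them is neutral. Conversely, a neutral word over them is trivial in the free group on $X_1,X_2,X_3$. Indeed, the graph monoid maps to the free group on $u,v$ by erasing the other vertices, and the elements $v^iuv^i$ generate a subgroup freely, as no letter $u^{\pm1}$ cancels in a reduced product of them.

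For $i\in\{1,2\}$, put
$$\mathsf{push}_i=X_i^+X_3^+,\qquad \mathsf{pop}_i=(X_3^-)^*X_i^-X_3^+,\qquad \mathsf{clean}=(X_3^-)^*.$$
We claim that a neutral word consisting of pushes and pops, optionally followed by a $\mathsf{clean}$, is well-bracketed. Fix a non-crossing matching of the letters that cancel in the free group. Call a pair *reversed* if its negative letter comes first, and suppose there is an innermost reversed pair.

- Suppose the pair is $X_i^-,X_i^+$ with $i\le2$. The segment it encloses ends with a letter $X_3^+$, whose partner lies to its left within the segment.
- Suppose the pair is $X_3^-,X_3^+$. The first letter belongs to a pop, and the letter $X_i^-$ of this pop is enclosed. Within the segment, it is preceded only by negative letters, so its partner lies to its right.

Both cases give a reversed pair further inside, which proves the claim.

Take a machine with two stacks over $\{1,2\}$ that accepts with empty stacks. We may assume that each of its transitions performs at least one operation on the first stack and then at least one on the second. We encode the operations as above and insert $\mathsf{sw}$ after each of the two parts. The run ends with $\mathsf{clean}.\mathsf{sw}.\mathsf{clean}$.

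A well-bracketed word does not end with $X_3^+$. In an accepting run, every visited thread therefore receives one of the last two visits. So only two threads are used, and they alternate. By the claim, erasing $X_3^\pm$ from their computations gives two valid stack histories that end empty. Conversely, a run of the machine is simulated on two threads by letting each pop and each $\mathsf{clean}$ remove all letters $X_3$ from the top. As emptiness of two-stack machines is undecidable, the theorem follows. ∎

## 7 Bounded Context Switching

We now restrict the runs and allow arbitrary graphs. As in [15], a computation is *dependent* if it does not use two distinct adjacent vertices. The number $\mathit{cs}(w)$ of context switches in $w$ is one less than the least number of dependent factors into which $w$ can be cut. Cutting off maximal dependent prefixes attains this minimum.

A run is *$k$-bounded* if every thread is visited at most $k$ times and the computation $w$ of each visit satisfies $\mathit{cs}(w)\le k$. Neither the number of threads nor the total number of switches is bounded.

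**Theorem 7.1.** *Given $G$, $A$, $q_{init}$, $q_{fin}$, and $k$, the existence of a $k$-bounded accepting run is decidable in Ackermannian time. For $k=2$ and any fixed graph that has a vertex without a loop, the problem is Ackermann-hard.*

We rely on two known results. First, for systems without $\mathsf{sw}$, one can decide in NP whether some path between two given states has a neutral computation $w$ with $\mathit{cs}(w)\le k$. Here the graph is part of the input and $k$ is unary [15]. Second, reachability in vector addition systems with states (VASS), from zero counters to zero counters, is Ackermann-complete [14, 4, 13].

**Summarizing Threads.** A *profile* is a sequence $(p_1,q_1)\dots(p_\ell,q_\ell)$ of pairs of states with $\ell\le k$. It is *realizable* if there are $\mathsf{sw}$-free paths from $p_i$ to $q_i$ with computations $w_i$ such that $\mathit{cs}(w_i)\le k$ for all $i$ and $w_1\cdots w_\ell$ is neutral.

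**Lemma 7.2.** *The realizable profiles can be computed in elementary time.*

*Proof.* Given a profile, take $\ell$ copies of $A$ without $\mathsf{sw}$-transitions, and connect $q_i$ in copy $i$ to $p_{i+1}$ in copy $i+1$. Let each copy record the vertices used in the current dependent factor and the number of context switches so far, and block if this number exceeds $k$. The resulting system has exponential size, and all its computations satisfy $\mathit{cs}(w)\le k(k+1)$. So the algorithm of [15] decides realizability. ∎

*Proof of Theorem 7.1.* For the upper bound, we construct a VASS with one counter for each non-empty profile. It counts the suspended threads whose outstanding visits form this profile. The thread visited last is kept in the control state instead. So the states are pairs $(p,\pi)$ of a state of $A$ and a profile, together with a final state and auxiliary states. From $(p,\pi)$, the VASS simulates one visit in three steps.

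1. Choose a profile $(p,q).\pi'$. Either check that it is realizable, which starts a new thread, or decrement its counter, which resumes a thread.
2. If $\pi$ is non-empty, increment its counter.
3. Go to $(p',\pi')$ for some transition $q\xrightarrow{\mathsf{sw}}p'$. If $q=q_{fin}$ and $\pi'$ is empty, the VASS may go to the final state instead.

We ask for a run from $(q_{init},\varepsilon)$ to the final state that starts and ends with zero counters.

In a $k$-bounded accepting run of $A$, the visits of each thread form a realizable profile, and the VASS can follow the run visit by visit. Conversely, take a run of the VASS. Give each new thread an unused identity, starting with $0$, and paths that realize its profile. Let the identity travel with the corresponding counter unit. Since the counters end at zero, every thread completes its profile and has a neutral computation. Since Step 1 precedes Step 2, consecutive visits belong to different threads. Hence we obtain a $k$-bounded accepting run. The construction takes elementary time, which gives the upper bound.

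For the lower bound, let $v$ be a vertex without a loop. Take a VASS with counters $1,\dots,d$ whose transitions change one counter by one. Replace each increment of counter $i$ by $\mathsf{sw}.(v^+)^i.\mathsf{sw}$ and each decrement by $\mathsf{sw}.(v^-)^i.\mathsf{sw}$.

In a $2$-bounded accepting run, a thread that executes any operation must execute $(v^+)^i$ in its first visit and $(v^-)^i$ in its second, for the same $i$. The threads thus match the decrements of each counter bijectively with earlier increments. So the run of the VASS stays non-negative and ends at zero. Conversely, such a run of the VASS admits such a matching. We use one thread for each matched pair and a new thread for each empty visit. ∎

## 8 Conclusion

Reachability in Petri nets with unordered data is undecidable. The reason is that a net which can tell two data apart can also certify, by the end of its run, that unboundedly many data were pairwise distinct. For valence systems, this shows that with unboundedly many threads, a restriction such as bounded context switching is needed even if the threads store only counters. A bound per thread is sufficient for every graph monoid.

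The classification of storage graphs is not complete. Theorem 6.1 leaves open the cliques with at most two Petri net counters and any number of blind counters, as well as the loop-free triangle. Similarly, our net has three unbounded places, and we do not know whether reachability is decidable with one or two.
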